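\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{idea}{Idea}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Loops}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\width}{width}

\title[The cogrowth of Thompson's groups]{Signature trees and the cogrowth of Thompson's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cogrowth series of a finitely generated group counts the words that represent the identity. We prove that for Thompson's groups $F$, $T$ and $V$ this series is not D-finite, whatever the finite symmetric generating set. The reason is that the return probabilities of every finitely supported symmetric random walk generating one of these groups satisfy $p_n\le\rho^n\exp(-n^{\delta})$ for large $n$, where $\rho$ is the spectral radius and $\delta>0$. For the standard generators of $F$ one can take $\delta=1/15$. A stretched exponential factor had been observed numerically by Elvey Price and Guttmann. The proof attaches a planar rooted tree to each closed walk and counts these trees through a preorder encoding, written in the signature notation of Ceballos and Gonz\'alez D'Le\'on. It also applies to the Higman--Thompson groups and to topological full groups of one-sided shifts of finite type.
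\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a group with a finite generating set $S=S^{-1}$. A \emph{loop} of length $n$ is a word $a_1a_2\cdots a_n$ in the alphabet $S$ whose product is the identity. We denote the number of such loops by $c_n$, and call $\sum_n c_nz^n$ the \emph{cogrowth series} of $(G,S)$. The number $p_n=c_n/|S|^n$ is the probability that the simple random walk on $G$ is back at its starting point at time $n$. Kesten \cite{Kesten1,Kesten2} showed that $p_n\le\rho^n$, where $\rho=\limsup p_n^{1/n}$ is the \emph{spectral radius}, and that $\rho=1$ exactly when $G$ is amenable.

There are two classical ways to ask for more information. The first is to look for the size of the ratio $p_n/\rho^n$. For even $n$ it has order $n^{-d/2}$ in $\ZZ^d$, and order $n^{-3/2}$ in nonelementary hyperbolic groups \cite{Gouezel}. The second is to ask whether the cogrowth series is \emph{D-finite}, that is, whether it satisfies a linear differential equation with polynomial coefficients. It is D-finite for free groups and for abelian groups, and further examples are given in \cite{ERRW,AER}. Garrabrant and Pak \cite{GP} gave linear groups and generating sets for which it is not. Bell and Mishna \cite{BM} proved that it is never D-finite for an amenable group of superpolynomial growth.

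Thompson's group $F$ (see \cite{CFP}) has received special attention in this story, because of the question of its amenability. Its cogrowth has been explored by computer in \cite{BCW,ERW,HHR,EPG}. From the first 32 nonzero terms, Elvey Price and Guttmann \cite{EPG} predicted that $p_n/\rho^n$ decays like a stretched exponential. The theorem of Bell and Mishna would rule out D-finiteness if $F$ were amenable, but according to a recent preprint \cite{OpenAI} it is not. Thompson's simple groups $T$ and $V$ contain nonabelian free subgroups, so that theorem does not reach them either. To our knowledge it has remained open whether the cogrowth series of $F$ is D-finite, and even whether $p_n/\rho^n$ decays faster than every power of $n$.

In this paper we answer both questions, for the three groups and for all finite symmetric generating sets. We make no use of amenability or of its failure. Our terminology for trees follows the signature Catalan combinatorics of Ceballos and Gonz\'alez D'Le\'on \cite{CG}, in which a family of objects is organized by an underlying planar rooted tree, and the tree is read in preorder as a lattice path. Loops can be organized in a similar way.

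\begin{idea}\label{idea:main}
A loop in a Thompson group has an underlying planar rooted tree, which records the intervals that it breaks. If the tree is wide, the loop can be altered in many independent places, and this makes such loops rare. If the tree is very tall, the loop travels too far. The remaining trees are few, and each of them confines its loops to a region that a random walk leaves easily.
\end{idea}

The outcome is the bound $p_n\le\rho^n\exp(-n^\delta)$, obtained without knowing the value of $\rho$. It implies that the cogrowth series is not D-finite. Since the trees may have nodes of different degrees, the same proof covers many relatives of $F$, $T$ and $V$. We do not determine the true order of $p_n/\rho^n$; see Section~\ref{sec:relation}.

\section{Preliminaries}

\subsection{Loops and the spectral radius}
Let $\mu$ be a probability measure on $G$ whose support $S$ is a finite generating set, and which is \emph{symmetric}: $\mu(a)=\mu(a^{-1})$. We write $|g|$ for the word length with respect to $S$, and put
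\[
m:=\min_{a\in S}\mu(a).
\]
A word $\gamma=a_1\cdots a_n$ has \emph{weight} $\mu(\gamma):=\mu(a_1)\cdots\mu(a_n)$ and \emph{positions} $g_t:=a_1\cdots a_t\in G$, for $0\le t\le n$. The weight of a set of words is the sum of their weights. We denote by $\Loops_n$ the set of loops of length $n$, and by $p_n=\mu^{*n}(1)$ its weight.

The operator $Pf(x)=\sum_a\mu(a)f(xa)$ on $\ell^2(G)$ is self-adjoint. Its norm is the spectral radius $\rho=\limsup p_n^{1/n}\in(0,1]$, see \cite{Kesten1}. The following standard fact goes back to Kesten's work.

\begin{lemma}\label{lem:abelian}
If $H$ is a finitely generated abelian subgroup of $G$, then $\mu^{*n}(H)\le\rho^n$ for all $n$.
\end{lemma}

\begin{proof}
For every nonempty finite $\Phi\subseteq H$ we have
\[
\rho^n\ge\frac{\langle P^n\one_\Phi,\one_\Phi\rangle}{|\Phi|}
=\sum_{h\in H}\mu^{*n}(h)\frac{|\Phi\cap\Phi h^{-1}|}{|\Phi|}.
\]
Along a F{\o}lner sequence of $H$ the right side tends to $\mu^{*n}(H)$.
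\end{proof}

\subsection{$s$-trees and $s$-Dyck paths}
A rooted tree is \emph{planar} when the children of each node are linearly ordered. Following \cite{CG}, the \emph{signature} of a finite planar rooted tree is the composition $s$ that lists, in preorder, the numbers of children of its internal nodes. Such a tree is an \emph{$s$-tree}. It has $|s|+1$ nodes, where $|s|$ is the sum of the parts of $s$. Writing $N$ for an internal node and $E$ for a leaf, again in preorder, gives its \emph{$s$-Dyck path}. An $s$-tree is determined by $s$ and this path \cite[Section~3.2]{CG}. The number of $s$-trees is the \emph{$s$-Catalan number} $C_s$.

From now on $\TT$ is an infinite planar rooted tree in which every node has at least $2$ and at most $D$ children. The \emph{depth} of a node is its distance to the root. For a finite set $I$ of nodes, $\width(I)$ is the largest number of nodes of $I$ that have the same depth. If $I$ is closed under taking ancestors, then $I$ together with the root and all children of nodes of $I$ is a finite planar rooted tree whose set of internal nodes is $I$. We call the trees obtained in this way the \emph{subtrees} of $\TT$.

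\begin{lemma}\label{lem:count}
The number of subtrees of $\TT$ with at most $M$ internal nodes is at most $2^{DM+2}$.
\end{lemma}

\begin{proof}
The signature $s$ of such a subtree satisfies $|s|\le DM$, so its $s$-Dyck path is a word in two letters of length at most $DM+1$. This word alone determines the subtree. Indeed, as we rebuild the tree in preorder, each letter $N$ is read at a known node of $\TT$, and the number of children of that node is the next part of $s$.
\end{proof}

\subsection{Groups acting on a planar tree}
Let $\partial\TT$ be the set of infinite paths that descend from the root. For a node $v$, let $\TT_v$ be the tree formed by $v$ and its descendants, and let the \emph{cone} $[v]\subseteq\partial\TT$ be the set of paths through $v$. Different nodes have different cones. Bijections of $\partial\TT$ act on the right, and a bijection is \emph{supported} in $[v]$ if it fixes every point outside $[v]$.

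\begin{definition}[Rigid nodes]
A bijection $g$ of $\partial\TT$ is \emph{rigid} at $v$ if its restriction to $[v]$ is induced by an isomorphism of planar rooted trees $\TT_v\to\TT_w$, for some node $w$. In that case we write $vg:=w$. We denote by $I(g)$ the set of nodes at which $g$ is not rigid, and by $V(\TT)$ the group of all $g$ for which $I(g)$ is finite.
\end{definition}

The set $I(g)$ is closed under taking ancestors. There is at most one isomorphism between two planar rooted trees, and isomorphisms can be composed and inverted. This gives the two rules below.
\begin{enumerate}
\item[(R1)] If $g$ is rigid at $v$, then $g^{-1}$ is rigid at $vg$, and $gh$ is rigid at $v$ if and only if $h$ is rigid at $vg$.
\item[(R2)] If $g\ne1$ is supported in $[v]$, then $g$ is not rigid at $v$.
\end{enumerate}

When $\TT$ is the infinite binary tree, $V(\TT)$ is Thompson's group $V$, and $I(g)$ is the set of carets in the domain tree of the reduced tree diagram of $g$. The groups $F$ and $T$ consist of the elements that preserve the left-to-right order of $\partial\TT$ and its cyclic order, respectively \cite{CFP}. Identify the nodes with binary words. The \emph{standard generators} of $F$ are the prefix replacements
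\begin{equation}\label{eq:generators}
x_0:\ (00,\,01,\,1)\mapsto(0,\,10,\,11),\qquad
x_1:\ (0,\,100,\,101,\,11)\mapsto(0,\,10,\,110,\,111)
\end{equation}
and their inverses.

\begin{definition}[Lush groups]\label{def:lush}
A finitely generated subgroup $G\le V(\TT)$ is \emph{lush} if it has the following two properties.
\begin{enumerate}
\item[(L1)] Every cone supports a nontrivial element of $G$.
\item[(L2)] There is $\lambda>1$ such that the set $I_r:=\bigcup_{|h|\le r}I(h)$ has $\width(I_r)\ge\lambda^r$ for all large $r$.
\end{enumerate}
\end{definition}

The admissible values of $\lambda$ depend on the generating set, but being lush does not. Our main results are the following.

\begin{theorem}\label{thm:decay}
Let $G$ be a lush group and let $\mu$ be a symmetric probability measure whose support is a finite generating set of $G$. Let $\lambda$ be as in \textup{(L2)} for this generating set, and let
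\[
0<\delta<\delta_0:=\Big(3+\frac{4\log(1/m)}{\log\lambda}\Big)^{-1}.
\]
Then $p_n\le\rho^n\exp(-n^{\delta})$ for all large $n$.
\end{theorem}

\begin{theorem}\label{thm:examples}
The following groups are lush:
\begin{enumerate}
\item Thompson's groups $F$, $T$ and $V$;
\item every finitely generated group between the Higman--Thompson groups $F_{k,q}$ and $V_{k,q}$, including these two groups and $T_{k,q}$;
\item the topological full group of the one-sided shift defined by a finite strongly connected directed graph with all out-degrees at least $2$.
\end{enumerate}
For the simple random walk on $F$ with its standard generators, the conclusion of Theorem~\ref{thm:decay} holds with $\delta=1/15$.
\end{theorem}

\begin{theorem}\label{thm:dfinite}
The cogrowth series of a lush group, and in particular of $F$, $T$ or $V$, is not D-finite for any finite symmetric generating set.
\end{theorem}

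The tree of a loop is constructed in Section~\ref{sec:tree}. The three cases of Idea~\ref{idea:main} are treated in Section~\ref{sec:families}, which ends with the proof of Theorem~\ref{thm:decay}. Theorems~\ref{thm:examples} and~\ref{thm:dfinite} are proved in Sections~\ref{sec:examples} and~\ref{sec:enumeration}.

\section{The $s$-tree of a loop}\label{sec:tree}

In this section and the next, $G$ and $\mu$ are as in Theorem~\ref{thm:decay}. We fix an integer $K\ge1$ such that every $a\in S$ is rigid at all nodes of depth $K$.

\begin{definition}[The tree of a loop]
For a loop $\gamma$ with positions $g_0,\dots,g_n$, let
\[
I(\gamma):=I(g_0)\cup I(g_1)\cup\dots\cup I(g_n).
\]
The \emph{tree of $\gamma$} is the subtree $\tau(\gamma)$ of $\TT$ whose set of internal nodes is $I(\gamma)$. The \emph{width} of $\gamma$ is $\width(I(\gamma))$.
\end{definition}

For a subtree $\tau$ we denote by $\Omega_\tau$ the set of $g\in G$ such that every node of $I(g)$ is an internal node of $\tau$. Thus all positions of $\gamma$ lie in $\Omega_{\tau(\gamma)}$.

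The \emph{rotation} $\gamma^{(t)}:=a_{t+1}\cdots a_na_1\cdots a_t$ is a loop with the same weight as $\gamma$. Its positions are the elements $g_t^{-1}g_j$, for $0\le j\le n$. Rotating a loop can change its width. For example, the loop $\gamma=x_0x_0x_0^{-1}x_0^{-1}$ in $F$ has $I(\gamma)=\{\emptyset,0,00\}$, whereas $I(\gamma^{(1)})=\{\emptyset,0,1\}$. Both trees have signature $(2,2,2)$. Their paths are $NNNEEEE$ and $NNEENEE$, and the widths are $1$ and $2$.

\begin{lemma}\label{lem:depth}
Every node of $I(g)$ has depth less than $K|g|$.
\end{lemma}

\begin{proof}
A generator is rigid at every node of depth $d\ge K$. Since it is already rigid at the ancestor of depth $K$, it sends that node to a node of depth at least $d-K$. By (R1) and induction, a product of $j$ generators is rigid at every node of depth at least $Kj$.
\end{proof}

\begin{lemma}\label{lem:rotation}
If $\gamma^{(t)}$ has width less than $\width(I_r)$, then there is $h\in G$ with $|h|\le r$ and $g_th\notin\Omega_{\tau(\gamma)}$.
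\end{lemma}

\begin{proof}
By hypothesis there is a node $v\in I_r\setminus I(\gamma^{(t)})$. Choose $h$ with $|h|\le r$ and $v\in I(h)$. All the elements $g_t^{-1}g_j$ are rigid at $v$. The case $j=0$ allows us to define $w:=vg_t^{-1}$, and then (R1) shows that all the $g_j$ are rigid at $w$. Hence $w\notin I(\gamma)$. On the other hand $wg_t=v\in I(h)$, so $w\in I(g_th)$ by (R1).
\end{proof}

\section{Three families of loops}\label{sec:families}

\subsection{Wide loops}
In a lamplighter group, a walk that returns to the identity pays a constant factor for each lamp that it visits (see \cite{PSC}). Here the nodes of $I(\gamma)$ at a fixed depth will play the role of the lamps.

Let $U:=\bigcup_{a\in S}I(a)$, a finite set of nodes. For $\gamma=a_1\cdots a_n\in\Loops_n$ and $v\in I(\gamma)$, let $t(v)\ge1$ be the first time $t$ at which $g_t$ is not rigid at $v$. By (R1), the node $vg_{t(v)-1}$ belongs to $I(a_{t(v)})\subseteq U$. For a depth $d$ and a node $u\in U$ we define
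\[
A_{d,u}(\gamma):=\{v\in I(\gamma)\mid v\text{ has depth }d\text{ and }vg_{t(v)-1}=u\}.
\]
Different nodes of $A_{d,u}(\gamma)$ have different times $t(v)$, because $v=ug_{t(v)-1}^{-1}$.

\begin{lemma}\label{lem:lamps}
For every $u\in U$ there is $\theta>0$ such that, for all $n$ and $d$,
\[
\sum_{\gamma\in\Loops_n}\mu(\gamma)\,(1+\theta)^{|A_{d,u}(\gamma)|}\le2\rho^n.
\]
\end{lemma}

\begin{proof}
By (L1) there is a nontrivial $b\in G$ supported in $[u]$. Fix a word $\beta$ for $b$, and let $\ell$ be its length. Suppose that some $g\in G$ is rigid at a node $v$ with $vg=u$. Then $b_v:=gbg^{-1}$ is supported in $[v]$, and there it is the copy of $b$ under the unique isomorphism $\TT_v\to\TT_u$. In particular $b_v$ does not depend on the choice of $g$. The elements $b_v$, for those $v$ of depth $d$ where they are defined, are nontrivial and have disjoint supports. They generate a finitely generated abelian subgroup $H\le G$.

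Given $\gamma\in\Loops_n$ and $B\subseteq A_{d,u}(\gamma)$, let $\gamma_B$ be the word obtained by inserting $\beta$ just before the letter $a_{t(v)}$, for each $v\in B$. It has length $n+\ell|B|$ and weight at least $m^{\ell|B|}\mu(\gamma)$. If $v_1,\dots,v_j$ are the nodes of $B$ in order of increasing time, its product is
\[
\big(g_{t(v_1)-1}\,b\,g_{t(v_1)-1}^{-1}\big)\cdots\big(g_{t(v_j)-1}\,b\,g_{t(v_j)-1}^{-1}\big)\,g_n=b_{v_1}\cdots b_{v_j}\in H.
\]

We claim that a word $\omega$ is equal to $\gamma_B$ for at most $\ell^j$ pairs $(\gamma,B)$ with $|B|=j$. The set $B$ is determined by the product of $\omega$: it consists of the nodes of depth $d$ on whose cones this product acts nontrivially. Suppose $j\ge1$, and let $t^*$ be the first time at which a position of $\omega$ fails to be rigid at some node of $B$. Write $t=t(v_1)$. The positions of $\omega$ before time $t$ are $g_0,\dots,g_{t-1}$, and they are rigid at all nodes of $B$. The position at time $t+\ell-1$ is $g_{t-1}b$, which is not rigid at $v_1$ by (R1) and (R2). Therefore
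\[
t\le t^*\le t+\ell-1,
\]
and $\omega$ leaves at most $\ell$ possibilities for $t$. Deleting the $\ell$ letters that begin at the $t$th one turns $\omega$ into $\gamma_{B\setminus\{v_1\}}$. The claim follows by induction on $j$.

The claim and Lemma~\ref{lem:abelian} give
\[
m^{\ell j}\sum_{\gamma\in\Loops_n}\mu(\gamma)\binom{|A_{d,u}(\gamma)|}{j}
\le\ell^j\,\mu^{*(n+\ell j)}(H)\le\ell^j\rho^{n}.
\]
We divide by $(2\ell)^j$ and sum over $j\ge0$. This proves the lemma with $\theta=m^\ell/(2\ell)$.
\end{proof}

\begin{proposition}\label{prop:wide}
There is $c>0$ such that, for all $n\ge1$ and $W>0$, the loops of length $n$ and width at least $W$ have weight at most $2K|U|\,n\,e^{-cW}\rho^n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:depth}, such a loop satisfies $|A_{d,u}(\gamma)|\ge W/|U|$ for some $u\in U$ and some $0\le d<Kn$. Let $\theta$ be the smallest of the finitely many constants of Lemma~\ref{lem:lamps}. Each of the $K|U|n$ pairs $(d,u)$ accounts for weight at most $2(1+\theta)^{-W/|U|}\rho^n$.
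\end{proof}

\subsection{Loops that travel far}
The next estimate is the Carne--Varopoulos bound in its $\ell^2$ form. We recall Carne's argument \cite{Carne}.

\begin{proposition}\label{prop:far}
For $n,R\ge1$, the loops of length $n$ that have a position $g_t$ with $|g_t|\ge R$ have weight at most $2n\,e^{-R^2/(2n)}\rho^n$.
\end{proposition}

\begin{proof}
Let $Z_t$ be the simple random walk on $\ZZ$, and let $\chi_j$ be the Chebyshev polynomial with $\chi_j(\cos\alpha)=\cos j\alpha$. Since $(\cos\alpha)^t=\mathbb E\cos(\alpha Z_t)$, we have
\[
P^t=\rho^t\sum_{j\ge0}\mathbb P(|Z_t|=j)\,\chi_j(P/\rho).
\]
Let $f$ be the indicator function of the identity. The function $\chi_j(P/\rho)f$ has norm at most $1$ and vanishes outside the ball of radius $j$. Hence, for $1\le t\le n$, the restriction of $P^tf$ to $\{|g|\ge R\}$ has norm at most
\[
\rho^t\,\mathbb P(|Z_t|\ge R)\le2\rho^te^{-R^2/(2n)}.
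\]
By the symmetry of $\mu$, the loops with $|g_t|\ge R$ have weight $\sum_{|g|\ge R}P^tf(g)\,P^{n-t}f(g)$. The Cauchy--Schwarz inequality bounds this by $2\rho^ne^{-R^2/(2n)}$, and we sum over $t$.
\end{proof}

\subsection{Confined loops}
The next lemma is a quantitative form of a familiar principle, seen for instance in Kesten's pattern theorem \cite{Kesten3}: forbidding a move that is always available lowers the exponential growth rate.

\begin{lemma}\label{lem:porous}
Let $r\ge1$, and let $\Omega\subseteq G$ be such that for each $x\in\Omega$ there is $h$ with $|h|\le r$ and $xh\notin\Omega$. Then the loops of length $n$ with all positions in $\Omega$ have weight at most
\[
\rho^n\exp\Big(-\frac{n\,m^{2r}}{2r}\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $1\in\Omega$. Let $Q$ be the self-adjoint operator on $\ell^2(\Omega)$ whose matrix is the restriction of the matrix of $P$. From each $x\in\Omega$ there is a path of exactly $r$ steps that visits the complement of $\Omega$. Following it and then retracing it gives a path from $x$ to $x$ that is counted by $P^{2r}$ and not by $Q^{2r}$. So for $x,y\in\Omega$,
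\[
P^{2r}(x,y)\ge Q^{2r}(x,y)+m^{2r}\one_{x=y}.
\]
It follows that $\rho^{2r}\ge\langle Q^{2r}f,f\rangle+m^{2r}$ for every nonnegative unit vector $f\in\ell^2(\Omega)$. As $Q$ has nonnegative entries, the supremum of $\langle Q^{2r}f,f\rangle$ over these vectors is $\|Q\|^{2r}$. Thus
\[
\|Q\|^{2r}\le\rho^{2r}-m^{2r}\le\rho^{2r}\exp(-m^{2r}).
\]
The weight to be estimated is $Q^n(1,1)\le\|Q\|^n$.
\end{proof}

We now compare the cost of confinement with the number of confining regions, as is done for the range of a random walk \cite{DV}. The sets $\Omega_\tau$ are large, but they are indexed by trees, and Lemma~\ref{lem:count} says that there are few of these.

\begin{proposition}\label{prop:confined}
Let $r,R$ be positive integers and let $0<W\le\width(I_r)$. Consider the loops of length $n$ whose rotations all have width less than $W$ and whose positions all satisfy $|g_t|<R$. Their weight is at most
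\[
2^{DKRW+2}\exp\Big(-\frac{n\,m^{2r}}{2r}\Big)\rho^n.
\]
\end{proposition}

\begin{proof}
Let $\gamma$ be such a loop. By Lemma~\ref{lem:depth}, the nodes of $I(\gamma)$ occupy at most $KR$ depths, so $\tau(\gamma)$ has at most $KRW$ internal nodes. By Lemma~\ref{lem:count} there are at most $2^{DKRW+2}$ possibilities for this tree.

Fix one of them, say $\tau$, and put
\[
\Omega:=\{x\in\Omega_\tau\mid xh\notin\Omega_\tau\text{ for some }h\text{ with }|h|\le r\}.
\]
By Lemma~\ref{lem:rotation}, each of our loops with tree $\tau$ has all its positions in $\Omega$. Since $\Omega\subseteq\Omega_\tau$, the set $\Omega$ satisfies the hypothesis of Lemma~\ref{lem:porous}. We apply that lemma and sum over $\tau$.
\end{proof}

\subsection{The stretched exponential bound}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $\kappa:=2\log(1/m)/\log\lambda$, so that $\delta_0=1/(2\kappa+3)$. Choose $\eta$ with $\delta<\eta<\delta_0$, and put
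\[
W:=n^{\eta},\qquad R:=\big\lceil\sqrt{nW}\,\big\rceil,\qquad r:=\lceil\log_\lambda W\rceil.
\]
For large $n$ we have $\width(I_r)\ge\lambda^r\ge W$ by (L2).

Every loop of length $n$ either has a rotation of width at least $W$, or has a position with $|g_t|\ge R$, or is covered by Proposition~\ref{prop:confined}. Each of the $n$ rotations is a bijection of $\Loops_n$ that preserves weights. Hence Propositions~\ref{prop:wide}, \ref{prop:far} and~\ref{prop:confined} give
\begin{equation}\label{eq:three}
\frac{p_n}{\rho^n}\le2K|U|\,n^2e^{-cW}+2n\,e^{-W/2}+2^{DKRW+2}\exp\Big(-\frac{n\,m^{2r}}{2r}\Big).
\end{equation}
In the last term, $RW=O(n^{1/2+3\eta/2})$, while $r=O(\log n)$ and
\[
n\,m^{2r}\ge m^2\,nW^{-\kappa}=m^2n^{1-\kappa\eta}.
\]
The inequality $\eta<1/(2\kappa+3)$ says exactly that $1-\kappa\eta>1/2+3\eta/2$. So the last term of \eqref{eq:three} is at most $\exp(-\sqrt n)$ for large $n$. As $\delta<\eta<1/3$, the sum of the three terms is at most $\exp(-n^\delta)$ for large $n$.
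\end{proof}

\section{Examples of lush groups}\label{sec:examples}

This section proves Theorem~\ref{thm:examples}. We will use the following criterion.

\begin{lemma}\label{lem:criterion}
Let $G\le V(\TT)$ be finitely generated and satisfy \textup{(L1)}. Suppose there is $d_0$ such that, for every node $v$ of depth $d_0$, some $g\in G$ is rigid at $v$ and sends it to a node of smaller depth. Then $G$ is lush.
\end{lemma}

\begin{proof}
Choose one such $g$ for each node of depth $d_0$, and one nontrivial element supported in $[v]$ for each node $v$ of smaller depth. Let $L$ bound the lengths of these finitely many elements. We show by induction that every node $v$ of depth $d$ belongs to $I_{L(d+1)}$.

For $d<d_0$ this is (R2). For $d\ge d_0$, the element $g$ chosen for the ancestor of $v$ at depth $d_0$ is rigid at $v$, and $vg$ has depth less than $d$. Thus $vg\in I(h)$ for some $h$ with $|h|\le Ld$, and $v\in I(gh)$ by (R1).

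There are at least $2^d$ nodes of depth $d$, so (L2) holds for $1<\lambda<2^{1/L}$.
\end{proof}

\subsection{Higman--Thompson groups}
Let $k,q\ge2$, and let $\TT$ be the tree in which the root has $q$ children and every other node has $k$. Its subtrees with at least one internal node are the $s$-trees with $s=(q,k,\dots,k)$. The group $V(\TT)$ is $V_{k,q}$, and its subgroups that preserve the linear and the cyclic order are $F_{k,q}$ and $T_{k,q}$. All of them are finitely generated \cite{Brown}. The groups usually indexed by $q=1$ coincide with those for $q=k$, and $k=q=2$ gives $F$, $T$ and $V$.

\begin{proposition}
Every finitely generated group $G$ with $F_{k,q}\le G\le V_{k,q}$ is lush.
\end{proposition}

\begin{proof}
Every cone supports a copy of $F_{k,k}$ contained in $F_{k,q}$, which gives (L1). We apply Lemma~\ref{lem:criterion} with $d_0=3$. Let $v$ have depth $3$, and take a subtree in which $v$ is a leaf, with $i$ leaves to its left and $j$ to its right. We choose a node $w$ of depth at most $2$ as follows.
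\begin{enumerate}
\item If $i=0$, then $w$ is the first child of the root.
\item If $j=0$, then $w$ is the last child of the root.
\item Otherwise $w$ is a child of the first child of the root, namely the one whose number of left siblings is positive and congruent to $i$ modulo $k-1$.
\end{enumerate}
In the smallest subtree with $w$ as a leaf, let $i'$ and $j'$ be the numbers of leaves to the left and to the right of $w$. Then $i'=0$ if and only if $i=0$, and $j'=0$ if and only if $j=0$. In both subtrees the number of leaves is congruent to $q$ modulo $k-1$, so $i'\equiv i$ and $j'\equiv j$ in all three cases.

Turning a leaf into an internal node adds $k-1$ leaves. We can therefore enlarge the two subtrees, keeping $v$ and $w$ as leaves, until $i=i'$ and $j=j'$. Matching their leaves from left to right defines an element of $F_{k,q}$ that is rigid at $v$ and sends it to $w$.
\end{proof}

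\subsection{Shifts of finite type}
Let $\Gamma$ be a finite strongly connected directed graph with $k$ vertices and all out-degrees at least $2$. Order its vertices, and order the edges that leave each vertex. The finite paths from each vertex form a planar rooted tree, and we join these $k$ trees under a new root to obtain $\TT$. If $k=1$ we omit the new root. Now $\partial\TT$ is the one-sided shift space of $\Gamma$, and the signatures of subtrees can have many different parts.

The \emph{type} of a path is its last vertex. The \emph{topological full group} $G$ consists of the bijections that match two finite partitions of $\partial\TT$ into cones, sending each cone to a cone of the same type by prefix replacement. It is a subgroup of $V(\TT)$, and Matui \cite{Matui} proved that it is finitely generated.

\begin{proposition}
This group $G$ is lush.
\end{proposition}

\begin{proof}
Any two disjoint cones of the same type are exchanged by an element of $G$ that fixes all other points. Moreover, every path can be extended by at most $k-1$ edges to a path of any given type. Below two different children of a node $v$ we therefore find nodes of the same type, and exchanging their cones gives (L1).

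If $v$ has depth $k+1$, choose a child of the root that is not an ancestor of $v$. Weakly below it there is a node of depth at most $k$ with the type of $v$. Exchanging the two cones shows that Lemma~\ref{lem:criterion} applies with $d_0=k+1$.
\end{proof}

\subsection{The standard generators of $F$}

\begin{proposition}
For the simple random walk on $F$ with $S=\{x_0^{\pm1},x_1^{\pm1}\}$ we have $p_n\le\rho^n\exp(-n^{1/15})$ for all large $n$.
\end{proposition}

\begin{proof}
Let $w$ be a binary word. By \eqref{eq:generators}, the element $x_1$ sends the node $100w$ rigidly to $10w$, and $x_1x_0^{-1}$ sends $101w$ rigidly to $10w$. Also $10\in I(x_1)$. By (R1), if $w$ has $i$ zeros and $j$ ones, then $10w\in I_{i+2j+1}$.

The number of words with $i+2j=r-1$ is the $r$th Fibonacci number. It is at least $\varphi^{r-2}$, where $\varphi=(1+\sqrt5)/2$. These words have at most $r$ different lengths, so $\width(I_r)\ge\varphi^{r-2}/r$ and (L2) holds for every $\lambda\in(1,\varphi)$. Since $m=1/4$ and
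\[
3+\frac{4\log4}{\log\varphi}=14.52\ldots<15,
\]
the statement follows from Theorem~\ref{thm:decay}.
\end{proof}

\section{Enumeration}\label{sec:enumeration}

\subsection{The cogrowth series}
To pass from asymptotics to differential equations we follow the strategy of \cite{GP,BM}. It rests on the following case of a theorem about $G$-functions.

\begin{theorem}[Andr\'e, Chudnovsky, Katz; see \cite{Andre}]\label{thm:ACK}
A D-finite power series with integer coefficients and positive radius of convergence satisfies a linear differential equation with polynomial coefficients whose singular points are all regular and have rational exponents.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:dfinite}]
Let $\mu$ be uniform on $S$. The series $f(z)=\sum_nc_nz^n$ has radius of convergence $z_0=1/(|S|\rho)$, and by Pringsheim's theorem it does not extend holomorphically to $z_0$. By Theorem~\ref{thm:decay}, the numbers $c_nz_0^n=p_n/\rho^n$ decay faster than every power of $n$. Hence every derivative of $f$ is bounded on $[0,z_0)$.

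Suppose that $f$ is D-finite. By Theorem~\ref{thm:ACK}, for small $x>0$ the function $f(z_0-x)$ is a finite sum of terms $x^\alpha(\log x)^jh(x)$, with $\alpha$ rational, $j\in\NN=\{0,1,\dots\}$ and $h$ holomorphic at $0$. Expand each $h$ and collect equal monomials. Since $f$ is not holomorphic at $z_0$, some monomial $x^\alpha(\log x)^j$ with $(\alpha,j)\notin\NN\times\{0\}$ has a nonzero coefficient. Among these take the least $\alpha$, and then the greatest $j$.

Let $k\in\NN$ be larger than $\alpha$. As $x\to0^+$, the $k$th derivative of this monomial is asymptotic to a nonzero multiple of $x^{\alpha-k}(\log x)^j$ if $\alpha\notin\NN$, and of $x^{\alpha-k}(\log x)^{j-1}$ if $\alpha\in\NN$. The $k$th derivative of the rest of the expansion has smaller order. So $f^{(k)}$ is unbounded near $z_0$, which is a contradiction.
\end{proof}

\subsection{The edge of the spectrum}
The numbers $p_n$ are the moments of a probability measure $\nu$ on $[-\rho,\rho]$, the spectral measure of $P$ at the identity. Theorem~\ref{thm:decay} shows that $\nu$ has very little mass near the ends of this interval.

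\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:decay}, for all small $\varepsilon>0$,
\[
\nu\{x\mid |x|\ge(1-\varepsilon)\rho\}\le16\exp(-\varepsilon^{-\delta}).
\]
\end{corollary}

\begin{proof}
For even $n$, the left side is at most $(1-\varepsilon)^{-n}p_n/\rho^n$. Take $n=2\lfloor1/\varepsilon\rfloor$. For $\varepsilon\le1/2$ we have $n\ge1/\varepsilon$ and $(1-\varepsilon)^{-n}\le16$.
\end{proof}

\section{Relation to the prediction of Elvey Price and Guttmann}\label{sec:relation}

For the standard generators of $F$, the numerical analysis in \cite{EPG} suggests that $\log(\rho^{2n}/p_{2n})$ grows like $n^\sigma$ times a power of $\log n$, with $\sigma$ close to $1/2$. Theorem~\ref{thm:examples} proves that this quantity is eventually at least $n^{1/15}$. We do not reach the predicted exponent, and we do not prove a stretched exponential bound in the other direction. Such a bound is a different kind of problem, since it is shown in \cite{EPG} that the predicted behavior is incompatible with the amenability of $F$.

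The trees used above do give a way to approach it, because for the groups $F_{k,q}$ the sets $\Omega_\tau$ are themselves $s$-Catalan families in the sense of \cite{CG}.

\begin{proposition}
Let $G=F_{k,q}$, let $\tau$ be a subtree with nonempty signature $s$, and let $\rho_\tau$ be the norm of the restriction of the matrix of $P$ to $\Omega_\tau$. Then $|\Omega_\tau|=C_s$, and $p_{2n}\ge\rho_\tau^{2n}/C_s$ for all $n$.
\end{proposition}

\begin{proof}
An element of $\Omega_\tau$ sends the leaves of $\tau$ rigidly and in order to the leaves of a subtree with the same number of leaves. That subtree has signature $s$ and determines the element, and every $s$-tree arises in this way. If $Q$ is the restricted matrix, then each diagonal entry of $Q^{2n}$ is at most $p_{2n}$. Thus $\rho_\tau^{2n}\le\operatorname{tr}Q^{2n}\le C_s\,p_{2n}$.
\end{proof}

Suppose that for some $\varepsilon>0$ and all large $a$ there were a tree $\tau$ with $a$ internal nodes and $\rho_\tau\ge(1-a^{-\varepsilon})\rho$. Since $\log C_s=O(a)$, the choice $a=\lceil n^{1/(1+\varepsilon)}\rceil$ would give $\log(\rho^{2n}/p_{2n})=O(n^{1/(1+\varepsilon)})$. We leave open whether such trees exist.

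\begin{thebibliography}{99}

\bibitem{AER} M. Aggarwal, M. Elder and A. Rechnitzer, \emph{On groups with D-finite cogrowth series}, preprint (2026), arXiv:2605.12793.

\bibitem{Andre} Y. Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem{BM} J. Bell and M. Mishna, \emph{On the complexity of the cogrowth sequence}, J. Comb. Algebra 4 (2020), 73--85.

\bibitem{Brown} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987), 45--75.

\bibitem{BCW} J. Burillo, S. Cleary and B. Wiest, \emph{Computational explorations in Thompson's group $F$}, in: Geometric group theory, Trends Math., Birkh\"auser, 2007, arXiv:math/0506346.

\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996), 215--256.

\bibitem{Carne} T. K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. 109 (1985), 399--405.

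\bibitem{CG} C. Ceballos and R. S. Gonz\'alez D'Le\'on, \emph{Signature Catalan combinatorics}, arXiv:1805.03863.

\bibitem{DV} M. D. Donsker and S. R. S. Varadhan, \emph{On the number of distinct sites visited by a random walk}, Comm. Pure Appl. Math. 32 (1979), 721--747.

\bibitem{ERRW} M. Elder, A. Rechnitzer, E. J. Janse van Rensburg and T. Wong, \emph{The cogrowth series for $BS(N,N)$ is D-finite}, Internat. J. Algebra Comput. 24 (2014), 171--187.

\bibitem{ERW} M. Elder, A. Rechnitzer and T. Wong, \emph{On the cogrowth of Thompson's group $F$}, Groups Complex. Cryptol. 4 (2012), 301--320.

\bibitem{EPG} A. Elvey Price and A. J. Guttmann, \emph{Numerical studies of Thompson's group $F$ and related groups}, Internat. J. Algebra Comput. 29 (2019), 179--243.

\bibitem{GP} S. Garrabrant and I. Pak, \emph{Words in linear groups, random walks, automata and P-recursiveness}, J. Comb. Algebra 1 (2017), 127--144.

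\bibitem{Gouezel} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014), 893--928.

\bibitem{HHR} S. Haagerup, U. Haagerup and M. Ramirez-Solano, \emph{A computational approach to the Thompson group $F$}, Internat. J. Algebra Comput. 25 (2015), 381--432.

\bibitem{Kesten1} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959), 336--354.

\bibitem{Kesten2} H. Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. 7 (1959), 146--156.

\bibitem{Kesten3} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. 4 (1963), 960--969.

\bibitem{Matui} H. Matui, \emph{Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. 705 (2015), 35--84.

\bibitem{OpenAI} OpenAI, \emph{Thompson's group $F$ is nonamenable}, preprint (September 2026), \url{github.com/openai/math}.

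\bibitem{PSC} C. Pittet and L. Saloff-Coste, \emph{On random walks on wreath products}, Ann. Probab. 30 (2002), 948--977.

\end{thebibliography}

\end{document}
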